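\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\FN}{F_{N}}
\newcommand{\inv}{^{-1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Lrat}{\Lambda_{\mathrm{rat}}}
\def\phi{\varphi}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\title{Hyperbolic free-by-surface groups and their laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

This paper is concerned with word-hyperbolic extensions
\[
1 \longrightarrow \FN \longrightarrow E \longrightarrow Q \longrightarrow 1
\]
of the free group $\FN$ of rank $N\geq 2$. Their geometry is closely tied to the action of $\Out(\FN)$ on the space $\Lambda^2(\FN)$ of {\em algebraic laminations} of Coulbois, Hilion and Lustig \cite{chl}. If an element of infinite order of $Q$ fixes a rational lamination, then $E$ contains $\Z^2$. If $E$ is hyperbolic and $Q$ is infinite, then $\partial E$ is the quotient of $\partial\FN$ by an algebraic lamination, which is made up of {\em ending laminations} indexed by the points of $\partial Q$, see \cite{mitra1,mitra2}.

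\smallskip

If $E$ is hyperbolic then so is $Q$ \cite{mosher1}. In all earlier examples known to us, $Q$ is in fact virtually free. It is a long-standing problem whether a hyperbolic group can have a non-elementary hyperbolic normal subgroup with a quotient that is not virtually free; for the version with a surface group as kernel see \cite{fm}. We prove that it can:

\begin{thm}\label{thm:surface}
Let $S$ be a closed surface of negative Euler characteristic. For every sufficiently large $N$ there is an action of $\pi_1S$ on $\FN$ such that $\FN\rtimes\pi_1S$ is word-hyperbolic.
\end{thm}

The construction applies to the groups
\[
Q(2m,q)=\langle\, r_s,\ s\in\Z/2m \ \mid\ r_s^{\,q}=1,\ r_sr_{s+1}=r_{s+1}r_s\,\rangle .
\]
For $q=2$ this is the reflection group of a right-angled hyperbolic $2m$-gon. For $q\geq 3$ it is a uniform lattice of one of Bourdon's buildings, and its boundary is the Menger curve \cite{bourdon}. We call two groups {\em commensurable} if they have isomorphic subgroups of finite index.

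\begin{thm}\label{thm:main}
Let $q\geq 2$, let $m\geq 4q+2$ be even, and let $Q'$ be any group commensurable with $Q(2m,q)$. For every sufficiently large $N$ there is an action of $Q'$ on $\FN$ such that $\FN\rtimes Q'$ is word-hyperbolic.
\end{thm}

Theorem \ref{thm:surface} follows by taking $q=2$ and $m=10$. For the space of laminations and its subset $\Lrat$ of rational laminations we deduce:

\begin{thm}\label{thm:lam}
For $S$ and $N$ as in Theorem \ref{thm:surface}, the group $\Out(\FN)$ has a subgroup $H\cong\pi_1S$ which acts freely on $\Lrat$. In particular every non-trivial element of $H$ is atoroidal. There is an $H$-invariant algebraic lamination without rational sublaminations which contains every accumulation point in $\Lambda^2(\FN)$ of the $H$-orbit of every rational lamination.
\end{thm}

The idea of the proof is as follows. We first replace $\FN$ by a virtually free group, which one should picture as the fundamental group of a graph with some {\em marked points}, each carrying a large finite group. The marked points move in the graph as one moves in $Q$. Whenever one crosses a wall of $Q$, a {\em twist} of finite order is performed around one of them. The motion is arranged so that the twists of intersecting walls commute, and so that any path between two marked points is hit by a twist within five steps along any geodesic of $Q$ (\S\S\ref{sec:walls}--\ref{sec:twists}). Because the finite groups are large, a letter inserted by one twist cannot be cancelled by the following ones. This forces words to grow (\S\ref{sec:cancel}).

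\smallskip

Three lines of earlier work lead to this paper. The first is the construction of hyperbolic extensions from the combination theorem of Bestvina and Feighn \cite{bf} and its generalization by Mj and Sardar \cite{ms}. For free kernels this was done in \cite{bf,brinkmann} with cyclic quotient and in \cite{bfh,kl,uyanik} with free quotient; for surface kernels see \cite{mosher2}. Dowdall and Taylor \cite{dt} gave a general sufficient condition in terms of the free factor complex, and under that condition the ending laminations are dual to $\R$-trees \cite{dkt}. The second is the idea of representing a surface group by attaching commuting automorphisms to intersecting curves, which goes back to Crisp and Wiest \cite{cw}; compare also \cite{clm,taylor}. The third, and the closest in its conclusion, is the construction by Kent and Leininger \cite{kentl} of purely pseudo-Anosov surface subgroups of mapping class groups. For a punctured surface these give surface subgroups of $\Out(\FN)$, but they fix the rational lamination defined by the punctures, so that the corresponding extensions of $\FN$ are not hyperbolic. Our construction does not use theirs.

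\smallskip

Apart from the combination theorems and standard facts about $Q(2m,q)$, the proof of Theorem \ref{thm:main} uses only reduced words and paths in a tree.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Flaring}\label{sec:flaring}

We recall the terminology of \cite{ms}. A {\em metric graph bundle} is a surjective simplicial map $X\to B$ between connected graphs, with edges of length $1$, which has the following two properties.
\begin{enumerate}
\item The fibre $X_b$ over each vertex $b$ is connected, and the distance $d_b$ in $X_b$ between two of its vertices is bounded by a function, independent of $b$, of their distance in $X$.
\item If $b$ and $b'$ are adjacent, every vertex of $X_b$ is adjacent to a vertex of $X_{b'}$.
\end{enumerate}
The bundle {\em flares} if for every $k\geq1$ there are $\lambda_k>1$, $n_k$ and $M_k$ such that the following holds. Whenever $(b_i)_{|i|\leq n_k}$ is a geodesic in $B$, and $(\xi_i)$, $(\xi'_i)$ are two lifts of it which are $k$-quasi-isometric embeddings, the numbers $d_i=d_{b_i}(\xi_i,\xi'_i)$ satisfy
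\[
d_0\geq M_k\quad\Longrightarrow\quad \lambda_k\, d_0\leq\max(d_{-n_k},d_{n_k}).
\]

\begin{thm}[{\cite[Theorem 4.3]{ms}}]\label{thm:ms}
Let $X\to B$ be a flaring metric graph bundle. Assume that $B$ is hyperbolic, that the fibres are uniformly hyperbolic, and that the barycentre maps $\partial^3X_b\to X_b$ are uniformly coarsely surjective. Then $X$ is hyperbolic.
\end{thm}

We use this theorem through the following statement about word lengths. A similar reduction is made in \cite{dt}.

\begin{prop}\label{prop:criterion}
Let $Q$ be a hyperbolic group with a fixed finite generating set, and let $Q_0$ be a subgroup of finite index. Let $G$ be a non-elementary hyperbolic group and $\Phi:Q_0\to\Aut(G)$ a homomorphism. For each $x\in Q$ let $S_x$ be a finite generating set of $G$, with word length $|\cdot|_x$, such that $S_{\gamma x}=\Phi(\gamma)(S_x)$ for all $\gamma\in Q_0$. Assume that there are $n\geq1$ and $C\geq 0$ with
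\begin{equation}\label{eq:flare}
3\,|g|_{x_0}\leq\max(|g|_{x_{-n}},|g|_{x_n})+C
\end{equation}
for every $g\in G$ and every geodesic $x_{-n},\ldots,x_n$ in $Q$. Then $G\rtimes_\Phi Q_0$ is hyperbolic.
\end{prop}

\begin{proof}
Let $X$ be the graph with vertex set $G\times Q$ in which $(g,x)$ is joined to $(gg',x)$ for $g'\in S_x$, and to $(g,x')$ for $x'$ adjacent to $x$. It is connected and locally finite. The group $G\rtimes Q_0$ acts on it by $(h,\gamma)(g,x)=(h\,\Phi(\gamma)(g),\gamma x)$, and the action on vertices is free with finitely many orbits. So it suffices to show that $X$ is hyperbolic.

As $Q_0$ has finite index, there is $D\geq1$ with $|\cdot|_{x'}\leq D\,|\cdot|_x$ whenever $x$ and $x'$ are adjacent. Hence
\begin{equation}\label{eq:proper}
d_X\big((g,x),(g',x')\big)\leq r\quad\Longrightarrow\quad |g\inv g'|_{x'}\leq rD^r .
\end{equation}
It follows that $X$ is a metric graph bundle over the Cayley graph of $Q$. Its fibres are Cayley graphs of $G$, in finitely many isometry classes. They thus satisfy both conditions on the fibres in Theorem \ref{thm:ms}.

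Let $(g_i,x_i)$ and $(g'_i,x_i)$ be $k$-quasi-isometric lifts of a geodesic $x_{-n},\ldots,x_n$. Put $g=g_0\inv g'_0$ and $r=kn+k$. Then $d_0=|g|_{x_0}$, and \eqref{eq:proper} gives $d_{\pm n}\geq|g|_{x_{\pm n}}-2rD^r$. By \eqref{eq:flare} the bundle flares, with $\lambda_k=2$, $n_k=n$ and $M_k=C+2rD^r$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Walls, colours and heights}\label{sec:walls}

From now on we fix $q\geq 2$ and an even integer $m\geq 4q+2$, and we put $Q=Q(2m,q)$, with the non-trivial powers of the $r_s$ as generating set. The group $Q$ is hyperbolic \cite{bourdon}. Being a graph product of finite cyclic groups, it is residually finite, and the centralizer of $r_s$ is generated by $r_{s-1}$, $r_s$ and $r_{s+1}$, see \cite{green}. The reader who is only interested in surfaces may take $q=2$, $m=10$, and think of the tiling of the hyperbolic plane by right-angled $20$-gons.

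\smallskip

We call the elements of $Q$ {\em chambers}, and the conjugates of $r_s$ {\em walls of type} $s$. The type is well defined, as one sees in the abelianization. The wall $xr_sx\inv$ is the {\em side} $s$ of the chamber $x$. For $s\in\Z/2m$ let $\delta(s)\in\{0,\ldots,m\}$ be the distance from $s$ to $0$ in the cycle $\Z/2m$. Two sides $s,t$ of a chamber are {\em adjacent} if $\delta(s-t)=1$ and {\em opposite} if $\delta(s-t)=m$.

A {\em gallery} is an edge path in the Cayley graph of $Q$. A step from $x$ to $xr_s^k$ {\em crosses} the wall $xr_sx\inv$. Note that these two chambers have the same sides $s-1$, $s$ and $s+1$. A geodesic gallery crosses no wall twice: otherwise the later of the two corresponding letters could be commuted next to the earlier one and merged with it.

\begin{defn}
A {\em tent} is a function $\phi:\Z/2m\to\Z$ of the form
\[
\phi(s)=c+\delta(s-r),\qquad r\in\Z/2m,\quad c\in\Z,\quad c\equiv r \bmod 2 .
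\]
Its {\em axis} is the class of $r$ in $\Z/m$.
\end{defn}

A tent satisfies $\phi(s)\equiv s \bmod 2$. If its axis is $s$, then $\phi(s-1)=\phi(s+1)$; otherwise $\phi(s-1)+\phi(s+1)=2\phi(s)$. Since $\delta(s-r-m)=m-\delta(s-r)$, there is exactly one tent with a prescribed axis and prescribed values at $s$ and $s+1$, provided these values differ by $1$ and have the right parities.

For each $s\in\Z/2m$ we choose a permutation $\rho_s$ of $\Z/m$ which is a product of two disjoint $q$-cycles, one containing $s+2$ and the other $s-2$. We require that $\rho_s$ fixes $s$ and all residues of the parity opposite to $s$. This is possible because $m/2-1\geq 2q$.

For a tent $\phi$ with axis $r$, let $\phi\cdot r_s$ be the tent with axis $\rho_s(r)$ which agrees with $\phi$ at $s$ and $s+1$. As $\rho_s$ fixes $s$, it agrees with $\phi$ at $s-1$ as well.

\begin{lem}\label{lem:action}
This defines a right action of $Q$ on the set of tents, which commutes with the addition of even constants.
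\end{lem}

\begin{proof}
Both $r_s$ and $r_{s+1}$ preserve the pair $(\phi(s),\phi(s+1))$. Hence it is enough to check the relations on the axes. There they hold, because $\rho_s$ has order $q$, and $\rho_s$ and $\rho_{s+1}$ have disjoint supports. The last assertion is immediate from the definition.
\end{proof}

The elements of $J=\{0,\ldots,m-1\}$ will be called {\em colours}. For $j\in J$ let $\phi_j$ be the tent $s\mapsto j+\delta(s-j)$. For every chamber $x$ the $m$ tents $\phi_j\cdot x$ have pairwise different axes.

\begin{defn}\label{def:height}
The {\em colour} of the wall $w=xr_sx\inv$ is the unique $j\in J$ such that $\phi_j\cdot x$ has axis $s$. For any $j\in J$, the $j$-th {\em height} of $w$ is
\[
h_j(w)=\begin{cases}(\phi_j\cdot x)(s+1)&\text{if $w$ has colour $j$,}\\ (\phi_j\cdot x)(s)&\text{otherwise.}\end{cases}
\]
\end{defn}

This does not depend on the choice of $x$. Indeed, each of the generators $r_{s-1},r_s,r_{s+1}$ of the centralizer of $r_s$ preserves the value at $s$ of every tent, and fixes every tent with axis $s$. When a chamber is given, we write $h_j(s)$ for the height of its side $s$.

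\begin{lem}\label{lem:heights}
Let $x$ be a chamber.

\smallskip\noindent
(a) Two different sides of $x$ have the same colour if and only if they are opposite. The colour of the side $s$ has the parity of $s$. The height $h_j(s)$ has the parity of $s+1$ if this colour is $j$, and that of $s$ otherwise.

\smallskip\noindent
(b) Let $r$ be a side of $x$ of colour $j$, and let $s\neq t$ be sides whose colours are not $j$. Then $|h_j(r+m)-h_j(r)|=m-2$, and
\[
|h_j(s)-h_j(r)|=\delta(s-r)-1,\qquad h_j(s)=h_j(t)\iff s+t=2r .
\]

\noindent
(c) If $k\not\equiv0 \bmod q$, then neither of the sides $s\pm2$ of $x$ has the same colour as one of the sides $s\pm2$ of $xr_s^k$.
\end{lem}

\begin{proof}
Part (a) follows from the definitions, since the $\rho_s$ preserve parities. In (b) the tent $\phi_j\cdot x$ equals $\delta(\,\cdot-r)$ up to an isometry of $\Z$, and the heights are obtained from this function by replacing the values $0$ and $m$ by $1$ and $m-1$. Part (c) says that $\rho_s^k$ maps the set $\{s-2,s+2\}$ off itself, which is true by the choice of $\rho_s$.
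\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Marked points in a tree}\label{sec:points}

Let $\Gamma$ be the graph with two vertices, called {\em even} and {\em odd}, and with $4m$ edges joining them. Let $T$ be its universal covering, with edges of length $1$, and let $F$ be the group of deck transformations. It is a free group which acts simply transitively on the even vertices of $T$, and also on the odd ones. We fix an even vertex $o$.

We distribute the edges of $\Gamma$ among the colours, four to each. The four edges of colour $j$ form a reduced loop of length $4$. We lift this loop to a line $\lambda_j:\Z\to T$ with $\lambda_j(0)=o$, and we let $f_j\in F$ be the element with $f_j\lambda_j(i)=\lambda_j(i+4)$ for all $i$.

\begin{defn}
The set of {\em marked points} is $V=F\times J$, with $F$ acting by left multiplication on the first factor. The marked point $v=(f,j)$ has {\em colour} $j$ and {\em line} $f\lambda_j$. Its {\em position} at the wall $w$ is the vertex
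\[
P_w(v)=f\lambda_j(h_j(w)).
\]
The {\em pivots} of a wall $w$ of type $s$ are the vertices of $T$ which have the parity of $s+1$. We say that $w$ {\em separates} $u,v\in V$ if there is a pivot of $w$ in the interior of the segment $[P_w(u),P_w(v)]$.
\end{defn}

\begin{rem}\label{rem:pivots}
By Lemma \ref{lem:heights}(a), the vertex $P_w(v)$ is a pivot of $w$ if and only if $v$ and $w$ have the same colour. Thus every pivot $y$ of $w$ is the position at $w$ of exactly one marked point, which we denote by $\nu_w(y)$. Moreover, if $u\neq v$ are not separated by $w$, then $d(P_w(u),P_w(v))$ is equal to $0$, $1$ or $2$, according as none, one or both of $u,v$ have the colour of $w$.
\end{rem}

The definitions of \S\ref{sec:walls} were made for the sake of the next proposition.

\begin{prop}\label{prop:separation}
Let $u\neq v$ be marked points. Every geodesic gallery of length $5$ crosses a wall which separates $u$ and $v$.
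\end{prop}

\begin{proof}
Call a wall {\em idle} if it does not separate $u$ and $v$. Suppose that $x_0,\ldots,x_5$ is a geodesic gallery and that the walls $w_1,\ldots,w_5$ which it crosses are all idle. For $1\leq i\leq4$, the walls $w_i$ and $w_{i+1}$ are different sides of $x_i$. Let $j$ and $l$ be the colours of $u$ and $v$.

\smallskip

Assume first that $j=l$. Then $v=fu$ with $1\neq f\in F$, and $P_w(v)=fP_w(u)\neq P_w(u)$ for every wall $w$. By Remark \ref{rem:pivots}, the walls $w_1$ and $w_2$ have colour $j$, and $f$ moves both $P_{w_1}(u)$ and $P_{w_2}(u)$ by the distance $2$. Since the translation length of $f$ is even and positive, it equals $2$, and both vertices lie on the axis of $f$. By Lemma \ref{lem:heights} they span a segment of length $m-2$ in the line of $u$. This is absurd, because any three consecutive edges of that line lie in different $F$-orbits.

\smallskip

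Hence $j\neq l$, and the lines of $u$ and $v$ have no common edge. Let $y$ and $y'$ be the points of these lines which are closest to each other. By adding constants to $h_j$ and $h_l$ we obtain functions $a$ and $b$ on the set of walls with $|a(w)|=d(y,P_w(u))$ and $|b(w)|=d(y',P_w(v))$. Then
\[
d(P_w(u),P_w(v))=|a(w)|+|b(w)|+d(y,y').
\]
Call a wall {\em neutral} if its colour is neither $j$ nor $l$. By Remark \ref{rem:pivots}, every idle wall satisfies $|a|+|b|\leq1$. If it is idle and neutral, then $a=b=0$ and $y=y'$, and its type has the parity of $y$.

\smallskip

We claim that any two different idle sides $s,t$ of a chamber are in one of the following situations:
\begin{enumerate}
\item[(i)] exactly one of them is neutral, and they are adjacent;
\item[(ii)] exactly one of them is neutral, $\delta(s-t)=2$, and the other one and the side between them have the colours $j$ and $l$, in some order;
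\item[(iii)] they have the colours $j$ and $l$, and $\delta(s-t)\leq2$.
\end{enumerate}
To see this, let $r$ and $r'$ be sides of colours $j$ and $l$, and apply Lemma \ref{lem:heights}(b). If $s$ and $t$ were both neutral, we would get $2r=s+t=2r'$, so that $r$ and $r'$ would be equal or opposite. Thus we may assume that $s$ has colour $j$. Then $t$ does not have colour $j$, since $m-2>2$. If $t$ has colour $l$, then
\[
2(\delta(s-t)-1)=|a(s)-a(t)|+|b(s)-b(t)|\leq 2,
\]
which gives (iii). If $t$ is neutral, then $\delta(s-t)-1=|a(s)|\leq1$. Here either (i) holds, or else $\delta(s-t)=2$ and $b(s)=0=b(t)$. In the latter case $s+t=2r'$, which gives (ii). This proves the claim.

\smallskip

In each of the two cases below we will find $\sigma\in\Z/2m$ such that the types of all the $w_i$ lie in $\{\sigma-1,\sigma,\sigma+1\}$. The geodesic word read along the gallery then has at most one letter of type $\sigma$, as such a letter commutes with all the others. By deleting it we obtain a geodesic gallery of length at least $4$ which crosses only walls among the $w_i$, of types alternately $\sigma-1$ and $\sigma+1$. We refer to it as the {\em shortened gallery}.

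\smallskip\noindent
{\em Case 1: $j$ and $l$ have different parities.} By symmetry we may assume that the types of all idle neutral walls have the parity of $j$. Then, in each of the situations (i), (ii) and (iii), the chamber $x_i$ has a side $\sigma_i$ of colour $l$ which is equal or adjacent to each of $w_i$ and $w_{i+1}$. The three sides equal or adjacent to $w_i$ are common to $x_{i-1}$ and $x_i$, and they have different colours. Hence $\sigma_1=\ldots=\sigma_4=\sigma$.

In the shortened gallery all types have the parity of $j$, so any two consecutive walls are in situation (ii). The walls are therefore alternately neutral and of colour $j$. Thus some wall is preceded and followed by walls of colour $j$, which contradicts Lemma \ref{lem:heights}(c).

\smallskip\noindent
{\em Case 2: $j$ and $l$ have the same parity.} Now (ii) cannot occur, and in (iii) we have $\delta(s-t)=2$. We note:
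\begin{itemize}
\item[$(*)$] A geodesic gallery cannot cross three idle non-neutral walls in a row.
\end{itemize}
Indeed, their colours would be $j,l,j$ or $l,j,l$, contrary to Lemma \ref{lem:heights}(c). In particular one of the $w_i$ is neutral. So $y=y'$, and by (i) the parity of $y$ is opposite to that of $j$.

If an idle wall $w$ has colour $j$, then $P_w(u)$ is a pivot of $w$ and hence has the parity of $y$. Thus $a(w)$ is even, and so it is $0$. Likewise $b(w)=0$ if $w$ is idle of colour $l$. By Lemma \ref{lem:heights}(b), the side between $s$ and $t$ in situation (iii) therefore satisfies $a=b=0$. Hence in both situations (i) and (iii) the chamber $x_i$ has a side $\sigma_i$, of the parity of $y$ and with $a=b=0$, which is equal or adjacent to each of $w_i$ and $w_{i+1}$.

Let $2\leq i\leq 4$. If $w_i$ is neutral, then by parity both $\sigma_{i-1}$ and $\sigma_i$ are equal to the type of $w_i$. If $w_i$ has colour $j$, then the two sides adjacent to it are neutral, and by Lemma \ref{lem:heights}(b) the function $b$ takes different values on them. So again $\sigma_{i-1}=\sigma_i$. For colour $l$ one argues in the same way with $a$. Thus $\sigma_1=\ldots=\sigma_4=\sigma$. The types in the shortened gallery do not have the parity of $y$, so none of its walls is neutral. This contradicts $(*)$.
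\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Twists}\label{sec:twists}

We fix the constants
\[
R=36(m+2),\qquad n=5R+1,
\]
and a homomorphism $x\mapsto\bar x$ from $Q$ to a finite group $\bar Q$ which is injective on the ball of radius $4n$. The walls crossed by a geodesic gallery of length $2n$ then have pairwise different images in $\bar Q$: after conjugation by the first chamber, they are different elements of this ball.

Let $A$ be the free $\Z/q$-module with one basis element $[\bar x,e]$ for each $\bar x\in\bar Q$ and each edge $e$ of $\Gamma$. If $e$ is an edge of $T$, the symbol $[\bar x,e]$ refers to its image in $\Gamma$. For a wall $w$ we denote by $A(w)$ the submodule spanned by the $[\bar w,e]$.

For every marked point $v$ we take a copy $A_v=\{a_v\mid a\in A\}$ of the finite abelian group $A$, and we define
\[
G=\Big(\mathop{\ast}_{v\in V}A_v\Big)\rtimes F,\qquad f\,a_v\,f\inv=a_{fv}.
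\]
This is the free product of $F$ with $m$ copies of $A$. In particular $G$ is finitely generated, virtually free and non-elementary.

\smallskip

The automorphisms that we need are a variant of the usual twists of a graph of groups (compare \cite{cl}), and we give explicit formulas for them. Let $T'$ be the set of vertices and midpoints of edges of $T$, and let $z_*$ be the midpoint of an edge at $o$.

\begin{defn}
A {\em placement} consists of an $F$-invariant set $Y$ of vertices of $T$ and of $F$-equivariant maps $P:V\to T'$ and $\nu:Y\to V$ with $P(\nu(y))=y$ for all $y\in Y$. A {\em weight} for the placement is an $F$-invariant function $\alpha$ which assigns an element $\alpha(y,e)\in A$ to every $y\in Y$ and every edge $e$ at $y$.
\end{defn}

Given a weight $\alpha$, we label the half-edge from $y\in Y$ to the midpoint of $e$ by $\alpha(y,e)_{\nu(y)}\in G$, and the reversed half-edge by the inverse. Half-edges at vertices outside $Y$ get the label $1$. For $z,z'\in T'$ let $\kappa_\alpha(z,z')$ be the product of the labels along the segment from $z$ to $z'$. Then
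\[
\kappa_\alpha(z,z')\,\kappa_\alpha(z',z'')=\kappa_\alpha(z,z''),\qquad f\,\kappa_\alpha(z,z')\,f\inv=\kappa_\alpha(fz,fz').
\]
These two identities show that the formulas
\[
\tau_\alpha(a_v)=\kappa_\alpha(z_*,P(v))\;a_v\;\kappa_\alpha(P(v),z_*),\qquad \tau_\alpha(f)=\kappa_\alpha(z_*,fz_*)\,f
\]
respect the relations of $G$. So they define an endomorphism $\tau_\alpha$ of $G$.

\begin{lem}\label{lem:additive}
For any two weights of the same placement one has $\tau_\alpha\tau_\beta=\tau_{\alpha+\beta}$. In particular the $\tau_\alpha$ are commuting automorphisms of $G$, with $\tau_\alpha^q=1$.
\end{lem}

\begin{proof}
For all $z,z'\in T'$ we have
\[
\tau_\alpha(\kappa_\beta(z,z'))=\kappa_\alpha(z_*,z)\,\kappa_{\alpha+\beta}(z,z')\,\kappa_\alpha(z',z_*).
\]
Indeed, both sides are multiplicative under concatenation, so it suffices to consider a vertex $z$ and the midpoint $z'$ of an edge $e$ at $z$. If $z\notin Y$, both sides are trivial. If $z\in Y$, both are equal to $\kappa_\alpha(z_*,z)\,\beta(z,e)_{\nu(z)}\,\kappa_\alpha(z,z_*)$, since $P(\nu(z))=z$ and $A$ is abelian. Substituting this identity in $\tau_\alpha(\tau_\beta(a_v))$ and $\tau_\alpha(\tau_\beta(f))$ gives $\tau_{\alpha+\beta}(a_v)$ and $\tau_{\alpha+\beta}(f)$. Finally, $\tau_0$ is the identity.
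\end{proof}

\begin{defn}
Every wall $w$ defines a placement, where $Y$ is the set of its pivots, $P=P_w$ and $\nu=\nu_w$. The {\em twist} $\tau_w\in\Aut(G)$ is the automorphism given by this placement and the weight $\alpha_w(y,e)=[\bar w,e]$.
\end{defn}

\begin{lem}\label{lem:commute}
If $w$ and $w'$ are adjacent sides of a chamber, then $\tau_w$ and $\tau_{w'}$ commute.
\end{lem}

\begin{proof}
Every vertex of $T$ is a pivot of exactly one of the two walls. Let $v$ be a marked point. If $v$ has the colour of $w$ or of $w'$, then $P_w(v)=P_{w'}(v)$ by Lemma \ref{lem:heights}(b). Otherwise $P_w(v)$ and $P_{w'}(v)$ are the endpoints of an edge; the first is not a pivot of $w$, and the second is not a pivot of $w'$.

In both cases let $P(v)$ be the midpoint of $[P_w(v),P_{w'}(v)]$. Together with $\nu=\nu_w\cup\nu_{w'}$ this is a placement, in which $Y$ is the set of all vertices. Extend $\alpha_w$ and $\alpha_{w'}$ by zero to weights for it. As $\kappa_{\alpha_w}(P_w(v),P(v))=1$ for all $v$, the first of these weights still defines $\tau_w$. Likewise the second defines $\tau_{w'}$. Now apply Lemma \ref{lem:additive}.
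\end{proof}

We label the edge from $x$ to $xr_s$ in the Cayley graph of $Q$ by the twist of the wall $xr_sx\inv$. By the last two lemmas, the product of the labels around any defining relation of $Q$ is trivial. Hence there is a map $\Theta:Q\to\Aut(G)$ with $\Theta(1)=1$ and
\begin{equation}\label{eq:theta}
\Theta(xr_s^k)=\Theta(x)\,\tau_w^k,\qquad\text{where } w=xr_sx\inv .
\end{equation}

To turn $\Theta$ into a homomorphism we have to account for the motion of the marked points. Let $Q_0$ be the set of all $\gamma\in Q$ with $\bar\gamma=1$ such that, for each $j\in J$,
\[
\phi_j\cdot\gamma=\phi_j+4\chi_j(\gamma)\qquad\text{for some integer }\chi_j(\gamma).
\]
There are only finitely many tents modulo constants in $4\Z$. So by Lemma \ref{lem:action} the set $Q_0$ is a subgroup of finite index, and the $\chi_j:Q_0\to\Z$ are homomorphisms. We let $Q_0$ act on $V$ by
\[
\gamma\,(f,j)=(f f_j^{-\chi_j(\gamma)},\,j).
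\]
This commutes with the action of $F$. It therefore defines a homomorphism $\mu:Q_0\to\Aut(G)$, where $\mu(\gamma)$ is the identity on $F$ and sends $a_v$ to $a_{\gamma v}$.

For a chamber $x$ and a marked point $v=(f,j)$ we consider the even vertex $\pi_x(v)=f\lambda_j\big((\phi_j\cdot x)(0)\big)$, and we put
\[
S'_x=\{f\in F\mid d(o,fo)=2\}\ \cup\ \{a_v\mid a\neq0,\ \pi_x(v)=o\},\qquad S_x=\Theta(x)(S'_x).
\]
There is exactly one marked point of each colour with $\pi_x(v)=o$. Hence $S'_x$ and $S_x$ are finite generating sets of $G$.

\begin{prop}\label{prop:phi}
The formula $\Phi(\gamma)=\Theta(\gamma)\mu(\gamma)$ defines a homomorphism $\Phi:Q_0\to\Aut(G)$, and $S_{\gamma x}=\Phi(\gamma)(S_x)$ for all $\gamma\in Q_0$ and $x\in Q$.
\end{prop}

\begin{proof}
Since $\phi_j\cdot\gamma x=\phi_j\cdot x+4\chi_j(\gamma)$, the walls $w$ and $\gamma w\gamma\inv$ have the same colour, and
\[
P_{\gamma w\gamma\inv}(\gamma v)=P_w(v),\qquad \pi_{\gamma x}(\gamma v)=\pi_x(v).
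\]
The two walls also have the same type and the same image in $\bar Q$. It follows that $\mu(\gamma)\,\tau_w\,\mu(\gamma)\inv=\tau_{\gamma w\gamma\inv}$ and $\mu(\gamma)(S'_x)=S'_{\gamma x}$. By \eqref{eq:theta} and induction on the length of $x$ we get
\[
\Theta(\gamma x)=\Theta(\gamma)\,\mu(\gamma)\,\Theta(x)\,\mu(\gamma)\inv ,
\]
and this implies both assertions.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Cancellation and growth}\label{sec:cancel}

Every $g\in G$ has a unique {\em normal form}
\[
g=g_1\cdots g_p\,f,\qquad 1\neq g_i\in A_{v_i},\quad v_i\neq v_{i+1},\quad f\in F .
\]
We call $g_i$ a {\em syllable at} $v_i$, and the corresponding element of $A$ its {\em value}. We write $\|g\|=p$. Given a wall $w$, we associate to $g$ the points
\[
z_0=z_*,\qquad z_i=P_w(v_i)\quad(1\leq i\leq p),\qquad z_{p+1}=fz_* .
\]

\begin{lem}\label{lem:syllables}
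Let $k\not\equiv0\bmod q$. The normal form of $\tau_w^k(g)$ is obtained from that of $g$ by the following operations, with no further reduction.
\begin{enumerate}
\item For each $0\leq i\leq p$ and each pivot $y$ of $w$ in the interior of $[z_i,z_{i+1}]$, a syllable at $\nu_w(y)$ with a non-zero value in $A(w)$ is inserted. These syllables are placed directly after $g_1\cdots g_i$, in the order given by the segment.
\item An element of $A(w)$ is added to the value of each $g_i$.
\item Those $g_i$ whose value has become zero are erased.
\end{enumerate}
\end{lem}

\begin{proof}
With $\kappa=\kappa_{k\alpha_w}$, Lemma \ref{lem:additive} gives
\[
\tau_w^k(g)=\kappa(z_0,z_1)\,g_1\,\kappa(z_1,z_2)\,g_2\cdots g_p\,\kappa(z_p,z_{p+1})\,f .
\]
Consider the path which is the concatenation of the segments $[z_i,z_{i+1}]$. If $z_i$ is a pivot, then $v_i=\nu_w(z_i)$ is the only marked point in that position, so $z_{i-1}$ and $z_{i+1}$ are different from $z_i$. Thus at each visit to a pivot $y$ the path arrives by some edge $e$ and leaves by some edge $e'$. The visit contributes the element $k([\bar w,e']-[\bar w,e])$ at $\nu_w(y)$. Different edges at $y$ have different images in $\Gamma$, so this element is zero only if $e=e'$.

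The visits in the interior of the segments give operation 1, and the visits at the $z_i$ give operation 2. After these two operations, neighbouring factors belong to different marked points: for two old syllables this is true by assumption, and the position of an inserted syllable differs from those of its neighbours.

If $g_i$ is erased, then its value has changed. So $z_i$ is a pivot at which the path does not backtrack. Hence, between two remaining syllables which are separated by a non-empty string of erased ones, the path is a non-degenerate geodesic. These two syllables have different positions, and therefore belong to different marked points. The resulting word is thus a normal form.
\end{proof}

We say that the inserted syllables are {\em born} and that the erased ones {\em die}. Every other syllable of $\tau_w^k(g)$ is identified with the syllable of $g$ from which it comes.

\smallskip

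We now fix $g\in G$ and a geodesic gallery $x_{-n},\ldots,x_n$. We call $g^{(t)}=\Theta(x_t)\inv(g)$ the word {\em at time} $t$, and we put $p_t=\|g^{(t)}\|$. By \eqref{eq:theta}, the word $g^{(t+1)}$ is the image of $g^{(t)}$ under $\tau_w^k$ for some $k\not\equiv0\bmod q$, where $w$ is the wall crossed between $x_t$ and $x_{t+1}$. Note that $|g|_{x_t}$ is the length of $g^{(t)}$ with respect to $S'_{x_t}$.

\begin{lem}\label{lem:compare}
For all $t$ one has $p_t\leq|g|_{x_t}$. For $t<n$ one has
\[
|g|_{x_t}\leq(m+2)(p_t+p_{t+1}+1).
\]
\end{lem}

\begin{proof}
Multiplication by an element of $S'_{x_t}$ creates at most one syllable. This gives the first inequality.

For the second, write $g^{(t)}=g_1\cdots g_pf$ with $p=p_t$, and define the $z_i$ by means of the wall $w$ crossed between $x_t$ and $x_{t+1}$. Put $y_0=o$, $y_i=\pi_{x_t}(v_i)$ and $y_{p+1}=fo$. Each $g_i$ is the conjugate of an element of $S'_{x_t}$ by the element of $F$ which takes $o$ to $y_i$. Moreover any $f'\in F$ is a product of $d(o,f'o)/2$ elements of $S'_{x_t}$. Hence
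\[
|g|_{x_t}\leq p+\frac12\sum_{i=0}^p d(y_i,y_{i+1}).
\]
The values of a tent differ by at most $m$, so $d(y_i,z_i)\leq m$. If $b_i$ is the number of pivots in the interior of $[z_i,z_{i+1}]$, then $d(z_i,z_{i+1})\leq 2b_i+2$. By Lemma \ref{lem:syllables} we have $\sum b_i\leq p_{t+1}$. Altogether $|g|_{x_t}\leq p+(p+1)(m+1)+p_{t+1}$.
\end{proof}

\begin{lem}\label{lem:growth}
For $t=0$ and $t=1$ one has
\[
p_t\leq 2+\frac6R\,\max(p_{-n},p_n).
\]
\end{lem}

\begin{proof}
The walls $w$ crossed by the gallery have different images in $\bar Q$, so the sum of the modules $A(w)$ is direct. A syllable born at the crossing of $w$ has a non-zero component in $A(w)$, and no later crossing changes this component. Hence a syllable that is born along the gallery does not die along it.

This has two consequences. First, there are altogether at most $p_n$ births and at most $p_{-n}$ deaths. Second, each syllable present at time $t$ is present at all earlier times or at all later times. So we have $p_i\geq p_t/2$ either for all $i\leq t$ or for all $i\geq t$. As $n=5R+1$, we can choose $R$ non-overlapping time intervals $[i,i+5]$ in $[-n,n]$, each with $p_i\geq p_t/2$.

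Consider one of these intervals, and two neighbouring syllables of $g^{(i)}$, at the marked points $u\neq v$. Assume that neither of them dies during the interval. By Proposition \ref{prop:separation}, one of the five walls separates $u$ and $v$. If the two syllables are still neighbours when this wall is crossed, then by Lemma \ref{lem:syllables} a syllable is born between them. Otherwise one has already been born between them.

There are at least $p_i-1$ pairs of neighbours, and a syllable belongs to at most two of them. Hence the number of births during the interval, plus twice the number of deaths, is at least $p_i-1$. Summing over the $R$ intervals we obtain
\[
R\,(p_t/2-1)\leq p_n+2p_{-n}\leq 3\max(p_{-n},p_n).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:hyperbolic}
The group $G\rtimes_\Phi Q_0$ is hyperbolic.
\end{prop}

\begin{proof}
Put $M=\max(|g|_{x_{-n}},|g|_{x_n})$. The last two lemmas and the choice of $R$ give
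\[
|g|_{x_0}\leq(m+2)\Big(5+\frac{12M}{R}\Big)=5(m+2)+\frac M3 .
\]
This is \eqref{eq:flare}, with $C=15(m+2)$. By Proposition \ref{prop:phi}, the other hypotheses of Proposition \ref{prop:criterion} hold as well.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Free kernels of every large rank}\label{sec:ranks}

It remains to replace $G$ by a free group of prescribed rank, and $Q_0$ by a prescribed group in its commensurability class. We use the following case of the combination theorem \cite{bf,km}: an amalgam of two hyperbolic groups over a subgroup which is quasi-convex and malnormal in both is hyperbolic.

\begin{lem}\label{lem:freeproduct}
Let a torsion-free group $H$ act on finitely generated free groups $F'$ and $F''$. If $F'\rtimes H$ and $F''\rtimes H$ are hyperbolic, then so is $(F'*F'')\rtimes H$.
\end{lem}

\begin{proof}
The last group is the amalgam of the first two over $H$. In each of them $H$ is a retract, hence undistorted, hence quasi-convex. If $1\neq f\in F'$ and $\gamma\in H\cap fHf\inv$, then projection to $H$ shows that $\gamma$ commutes with $f$. Since a hyperbolic group contains no $\Z^2$, we get $\gamma=1$. So $H$ is malnormal in $F'\rtimes H$, and similarly in $F''\rtimes H$.
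\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $G$ has a characteristic subgroup $F'$ of finite index which is free and non-abelian. By Proposition \ref{prop:hyperbolic} the group $F'\rtimes Q_0$ is hyperbolic. As $Q$ is hyperbolic and residually finite, it is virtually torsion-free. Hence $Q'$ has a torsion-free normal subgroup $H$ of finite index which is isomorphic to a subgroup of finite index of $Q_0$. This gives an action $\Psi$ of $H$ on $F'$ with hyperbolic semidirect product.

Let $c_1,\ldots,c_d$ be representatives for the cosets of $H$ in $Q'$. We let $Q'$ act on the free product of $d$ copies of $F'$: if $\gamma c_i=c_{i'}\eta$ with $\eta\in H$, then $\gamma$ maps the $i$-th copy to the $i'$-th copy by $\Psi(\eta)$. The subgroup $H$ preserves each copy, and acts on the $i$-th one by $\gamma\mapsto\Psi(c_i\inv\gamma c_i)$. Each of the $d$ resulting semidirect products is isomorphic to $F'\rtimes_\Psi H$. By Lemma \ref{lem:freeproduct}, and since $H$ has finite index in $Q'$, we obtain a hyperbolic group $F_{N_0}\rtimes Q'$ with $N_0\geq2$.

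The kernel of the natural map $F_{N_0}\to(\Z/N_0)^{N_0}$ is characteristic and of finite index, so its semidirect product with $Q'$ is hyperbolic too. Its rank $N_1=1+N_0^{N_0}(N_0-1)$ is prime to $N_0$. Every sufficiently large $N$ is therefore of the form $k_0N_0+k_1N_1$ with $k_0,k_1\geq0$. We let $Q'$ act factorwise on the free product $\FN$ of $k_0$ copies of $F_{N_0}$ and $k_1$ copies of $F_{N_1}$. By Lemma \ref{lem:freeproduct} the group $\FN\rtimes H$ is hyperbolic, and hence so is $\FN\rtimes Q'$.
\end{proof}

The fundamental groups of all closed surfaces of negative Euler characteristic are commensurable with each other, and with the cocompact reflection group $Q(20,2)$. Thus Theorem \ref{thm:surface} is proved as well.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The action on laminations}\label{sec:lam}

We follow the notation of \cite{chl}. An {\em algebraic lamination} is a non-empty closed set of pairs of distinct points of $\partial\FN$, called its {\em leaves}, which is invariant under $\FN$ and under exchange of the two points. For $1\neq g\in\FN$, the smallest such set which contains $(g^{-\infty},g^{+\infty})$ is denoted by $L(g)$. The {\em rational} laminations are the finite unions of laminations $L(g)$. The space $\Lambda^2(\FN)$ is compact and metrizable, and if $L_k$ converges to $L$, then every leaf of $L$ is a limit of leaves of the $L_k$, see \cite[\S6]{chl}.

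\begin{proof}[Proof of Theorem \ref{thm:lam}]
Let $H=\pi_1S$, and let $E=\FN\rtimes H$ be hyperbolic. If $1\neq\gamma\in H$ fixes a rational lamination, then some positive power $\gamma^k$ fixes the conjugacy class of an element $g\neq1$ of $\FN$. A suitable lift of $\gamma^k$ to $E$ then commutes with $g$, and together they generate $\Z^2$, which is impossible. So $H$ acts freely on $\Lrat$. In particular it embeds in $\Out(\FN)$, and its non-trivial elements have no non-trivial periodic conjugacy class.

By \cite{mitra2}, the inclusion of a hyperbolic normal subgroup in a hyperbolic group extends continuously to the boundaries. Let $\iota:\partial\FN\to\partial E$ be this extension. It is $E$-equivariant, where $E$ acts on $\partial\FN$ through conjugation. Hence
\[
L_E=\{(X,X')\mid X\neq X',\ \iota(X)=\iota(X')\}
\]
is closed, symmetric, and invariant under $\FN$ and $H$. It contains no pair $(g^{-\infty},g^{+\infty})$, because $g$ has two different fixed points in $\partial E$.

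The remaining argument is in the spirit of \cite{mitra1}. Let $L$ be rational, and suppose that $\gamma_kL$ converges to $L'$, where the $\gamma_k\in H$ are pairwise different. Let $(X,X')$ be a leaf of $L'$. After passing to a subsequence, it is the limit of leaves $\tilde\gamma_k(g^{-\infty},g^{+\infty})$, where $g\neq1$ is fixed and $\tilde\gamma_k\in E$ is a lift of $\gamma_k$. The cosets $\tilde\gamma_k\langle g\rangle$ are uniform quasi-geodesics in $E$. They project to the points $\gamma_k$ of $H$, so their distance from the identity tends to infinity. Thus the visual distance between their two endpoints tends to $0$, and $\iota(X)=\iota(X')$. This shows $L'\subset L_E$. Such limits $L'$ exist by compactness, so $L_E$ is non-empty and is an algebraic lamination.
\end{proof}

\begin{rem}
By \cite{mitra1}, the lamination $L_E$ is the union of the ending laminations associated to the points of $\partial H$. Theorem \ref{thm:surface} therefore provides families of ending laminations in $\FN$ which are indexed by a circle. Theorem \ref{thm:main} with $q\geq3$ provides families indexed by a Menger curve.
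\end{rem}

We close with what the construction leaves open. The ranks which it produces are very large. Moreover, the subgroups of $\Out(\FN)$ obtained in \S\ref{sec:ranks} preserve a free product decomposition, so they do not satisfy the condition of \cite{dt}.

\begin{quest}
What is the smallest $N$ for which there is a hyperbolic extension of $\FN$ by a closed hyperbolic surface group? Can all non-trivial elements of the surface group act as fully irreducible automorphisms? Can the surface be replaced by a closed hyperbolic $3$-manifold?
\end{quest}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
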